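# A dimension-free bound for Mordell–Weil ranks of elliptic Calabi–Yau varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an elliptic Calabi–Yau variety with nonzero discriminant divisor has Mordell–Weil rank at most 34, in every dimension. Our bounds imply the conjecture of Grassi, Miranda, Paranjape, Srinivas and Weigand, which predicts a bound linear in the dimension. For threefolds of Kodaira dimension zero we prove the sharp bound 18. For Calabi–Yau threefolds we obtain 17, and 16 when the base is $\mathbb P^2$.

## 1. Introduction

We work over $\mathbb C$. Let $B$ be a normal projective variety, $E$ an elliptic curve over $\mathbf K=\mathbb C(B)$, and $X$ a smooth projective model of the total space. Put $r=\operatorname{rk}E(\mathbf K)$. Let $\Delta$ be the minimal discriminant divisor on $B$, and put $\Lambda=\Delta/12$. We say that $(B,E)$ is of **Calabi–Yau type** if
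$$\kappa(X)\ge0,\qquad K_B+\Lambda\equiv0,\qquad \Lambda\ne0 .$$

This is the setting of [GMPSW] in Kodaira dimension zero. It includes every elliptic fibration with a rational section and $\Lambda\neq0$ whose total space has canonical singularities and torsion canonical class (see §2). Without the condition $\Lambda\ne 0$ the rank is unbounded, already for étale quotients of products of elliptic curves.

### Previous results

The best previous general bounds are due to Grassi, Miranda, Paranjape, Srinivas and Weigand [GMPSW]. They build on work in physics by Lee–Weigand, Lee–Oehlmann and Martucci–Risso–Weigand; see the recent survey [Lee].

| Total space | Bound in [GMPSW] | This paper |
|---|---|---|
| Calabi–Yau threefold over $\mathbb P^2$ | 28 | **16** |
| Other Calabi–Yau threefolds | 18 | **17** |
| Threefold with $\kappa=0$ | 810 | **18** (sharp) |
| Fourfold with $K\equiv0$ | 38, under assumptions on the base | **30** |
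| Calabi–Yau $n$-fold | $10n-2$ (conjectured) | **34** |

The largest known rank of a Calabi–Yau threefold is 12 [Bu]. In physics, Park and Taylor [PT] derived the bound 17 from anomaly cancellation for purely abelian theories without tensor multiplets. These correspond to a special class of fibrations over $\mathbb P^2$.

### New results

**Theorem A.** *If $(B,E)$ is of Calabi–Yau type, then $r\le34$. If $\dim B\le5$, then $r\le 34-(5-\dim B)^2$.*

**Theorem B.** *Let $(B,E)$ be of Calabi–Yau type with $\dim B=2$.*

1. *We have $r\le18$, and this bound is attained.*
2. *If $h^{3,0}(X)=1$ and $h^{2,0}(X)=0$, as for Calabi–Yau threefolds, then $r\le17$.*
3. *If $B=\mathbb P^2$, then $r\le16$.*

**Corollary C.** *Let $(B,E)$ be of Calabi–Yau type. Let $B\dashrightarrow B^+$ be a birational contraction to a Mori fibre space with general fibre $F$. Then*
$$r\le 18,\ 18,\ 30,\ 33,\ 34\qquad\text{for}\qquad \dim F=1,\ 2,\ 3,\ 4,\ \ge5$$
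*respectively. In particular the conjecture $r\le10(\dim F+1)-2$ of [GMPSW, §8] holds.*

Theorem B rests on a result that needs no Calabi–Yau hypothesis.

**Theorem D.** *Let $E$ be a nonconstant elliptic curve over $\mathbb C(\mathbb P^2)$ whose conductor has degree $n$.*

1. *If $h^{3,0}(X)>0$, then $r\le n/2-2$.*
2. *If the minimal Weierstrass model over $\mathbb P^2$ has canonical singularities, then $r\le141$.*

Part 2 applies to $y^2=x^3+g$ when the plane curve $g=0$ has degree divisible by 6 and only nodes and cusps. The bounds for this case in [CL] and [Kl] grow linearly with the degree.

Among these bounds we claim sharpness only for 18. The optimal constant in Theorem A lies between 18 and 34.

### Method

As in [GMPSW], we restrict to rational curves. We first descend to the field of moduli of $E$ together with its points. We then bound the rank using the conormal bundle of the base in a Kuga variety. The rational curves come from a refinement of the optimal bend-and-break theorem of Jovinelly, Lehmann and Riedl [JLR].

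Theorem D comes from Bogomolov's inequality, applied to a good filtration of a $\mathcal D$-module. The computation in [PT] suggested looking for a quadratic inequality of this kind.

## 2. Notation and test curves

Write $E:y^2=x^3+fx+g$ and $\omega=dx/y$. For a prime divisor $P\subset B$ with local equation $t$, put
$$m_P=\min\{\operatorname{ord}_P(f)/4,\ \operatorname{ord}_P(g)/6\},\qquad a_P=m_P-\lfloor m_P\rfloor,\qquad L=-\sum\lfloor m_P\rfloor P .$$
We identify $\mathcal O(L)$ at $P$ with the module generated by the minimal differential $t^{\lfloor m_P\rfloor}\omega$.

The conductor $N$ has coefficient $0$, $1$ or $2$ at $P$ for good, multiplicative or additive reduction. The reduction is additive exactly when $a_P>0$. We have
$$N\le\Delta\sim12L .$$

If $E$ is nonconstant, which holds when $\Lambda\neq0$, then $E(\mathbf K)$ is finitely generated by the Lang–Néron theorem. Specialization at a very general point of $B$ is therefore injective.

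A nonzero $m$-canonical form on $X$ can be written $\Omega=\eta\otimes\omega^m$, with $\eta$ a rational $m$-canonical form on $B$. It is regular on the smooth locus of the minimal Weierstrass model, so $\operatorname{div}\eta+mL\ge0$. For Calabi–Yau type this divisor is numerically trivial. Hence
$$\operatorname{div}\eta+mL=0. \tag{1}$$

Equation (1) also holds if $\Omega$ trivializes $mK_Y$ for a projective model $Y\to B$ with canonical singularities. Indeed, suppose $P$ occurred in $\operatorname{div}\eta+mL$. Over the generic point of $P$, the form $\Omega/t$ would be regular on the minimal Weierstrass model, which has Du Val singularities there. It would then be regular on $Y$ over that point, although $\Omega$ vanishes nowhere on $Y$. So such fibrations are of Calabi–Yau type when $\Lambda\ne0$.

We use two known theorems.

- **[Ko, Theorem 2.6].** If a surjective morphism $\pi:X_0\to B_0$ of smooth projective varieties is smooth outside a normal crossing divisor of $B_0$, then $\pi_*\omega_{X_0/B_0}$ is locally free.
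- **[CP].** If $X$ is smooth and projective with $K_X$ pseudoeffective, then every torsion-free quotient of $\Omega^1_X$ has pseudoeffective determinant.

**Lemma 2.1.** *Let $(B,E)$ be of Calabi–Yau type. Suppose $E$ is the base change of a curve $E_0$ over a subfield $\mathbb C\subset\mathbf K_0\subset\mathbf K$. Then every projective model of $\mathbf K_0$ is dominated by a smooth projective model $B_0$ admitting morphisms $C\to B_0$ from smooth projective curves with*
$$0<L_0\cdot C\le-K_{B_0}\cdot C .$$
*Here $L_0$ is the divisor $L$ of $E_0$. The image of $C$ can be chosen not to lie in a given countable union of proper subvarieties.*

*Proof.* Choose $B_0$ and a smooth projective model $\pi:X_0\to B_0$ of $E_0$ that is smooth outside a normal crossing divisor. The line bundle $\pi_*\omega_{X_0/B_0}$ equals $\mathcal O(L_0)$, since this holds in codimension one by Kodaira's formula. So local sections of $K_{B_0}+L_0$ give regular top forms on $X_0$.

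Let $\mathcal G\subset\Omega^1_X$ be the saturated subsheaf generically spanned by differentials of functions on $X_0$. Let $\phi:X\dashrightarrow B_0$ be the natural map. Pulling back top forms shows that $\det\mathcal G-\phi^*(K_{B_0}+L_0)$ is effective. By [CP], $K_X-\det\mathcal G$ is pseudoeffective. Hence
$$K_X-\phi^*(K_{B_0}+L_0)\ \text{ is pseudoeffective.} \tag{2}$$

Take $X$ to resolve a normal projective model $W\to B$ that is the minimal Weierstrass model over $B_{\rm reg}$. Over $B_{\rm reg}$, the class $K_W$ is the pullback of $K_B+L$.

Let $C\subset B_{\rm reg}$ be a very general complete intersection curve of very ample divisors. Let $\widetilde C$ be a general hyperplane section of $W|_C$. The curves $\widetilde C$ form a covering family, and a general member avoids any given closed subset of codimension two. They therefore lift to $X$ with $K_X\cdot\widetilde C=0$. Now (2) gives $(K_{B_0}+L_0)\cdot C\le0$.

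The map $B\dashrightarrow B_0$ is defined along $C$, and $C$ meets $\Delta$. A point of $C\cap\Delta$ must map into the discriminant $\Delta_0$ of $E_0$, since good reduction is preserved by pullback. Thus $12L_0\cdot C=\Delta_0\cdot C>0$. ∎

## 3. Bend-and-break with rounding

For an integral divisor $H$, the following bound is that of [JLR]. We need to control the rounded-up pullback of a $\mathbb Q$-divisor. Step 2 below reproves the degeneration used in [JLR], and Step 4 is the new point.

**Proposition 3.1.** *Let $B$ be smooth and projective of dimension $d$, and let $H$ be a nef $\mathbb Q$-divisor. Let $\varphi:C\to B$ be a morphism from a smooth projective curve with $K_B\cdot C<0$ and $\varphi(C)\not\subset\operatorname{Supp}H$. Let $c$ be an integer with*
$$c\ge(d+1)\frac{\lceil H\rceil\cdot C}{-K_B\cdot C}.$$
*Then for all but finitely many $p\in C$ there is a nonconstant $\rho:\mathbb P^1\to B$ through $\varphi(p)$ with $\deg\lceil\rho^*H\rceil\le c$.*

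*Proof.* Put $G=\lceil H\rceil$, $A=G-H\ge0$ and $\lambda=-K_B\cdot C$. Note that $c\ge0$. Fix a very ample divisor $D$ and an integer $e>0$ with $eH$ integral. Choose a rational $\alpha>0$ with
$$(d+1)\,(G+\alpha D)\cdot C/\lambda<c+1/e .$$
Put $b=2(c+1)/\alpha$. Choose a rational $\varepsilon$ with $0<\varepsilon<\min\{\alpha/2,\,1/(eb)\}$.

**Step 1: reduction to positive characteristic.** Spread out the data over a finitely generated $\mathbb Z$-algebra, keeping $H+\varepsilon D$ ample. The nonconstant maps $\rho:\mathbb P^1\to B$ of $D$-degree at most $b$ with $\rho(0)\notin\operatorname{Supp}H$ form a scheme of finite type. On it the condition $\deg\lceil\rho^*H\rceil\le c$ is constructible.

By Chevalley's theorem, it suffices to find such maps through all but finitely many points of $C$ in each closed geometric fibre. We now work in such a fibre.

Precompose $\varphi$ with a Frobenius map of large degree $q$, obtaining $\varphi':C'\to B$. Put
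$$k=\left\lfloor\frac{q\lambda+d(1-g(C))}{d+1}\right\rfloor .$$
For large $q$ we have $k\ge3$ and
$$q\,(G+\alpha D)\cdot C<k\,(c+1/e). \tag{3}$$
Take any $k$ distinct points $p_i\in C'$ not mapping to $\operatorname{Supp}H$. It suffices to find the required curve through one of the points $\varphi'(p_i)$.

**Step 2: a degeneration with $k$ trees.** By the usual deformation estimate, there is an irreducible family $S\ni\varphi'$ of maps agreeing with $\varphi'$ at all $p_i$, with
$$\dim S\ge q\lambda+d(1-g(C))-kd\ge k.$$

Embed $B\subset\mathbb P^\ell$ by $D$, and put $\delta=qD\cdot C$. We may assume $\delta>2g(C)$. Let $Q\to\operatorname{Pic}^\delta(C')$ be the projective bundle of lines in the spaces $H^0(C',\mathcal L)^{\oplus(\ell+1)}$. Then $S$ maps injectively to $Q$.

Evaluation at a point $p\in C'$ gives $\ell+1$ sections of a line bundle on $Q$, and this line bundle is ample. To see this, normalize the Poincaré bundle at $p$, and let $\mathcal V$ be its direct image. The bundle of lines in $\mathcal V$ is $\operatorname{Sym}^\delta C'$. Its $\mathcal O(1)$ is given by the ample divisor $p+\operatorname{Sym}^{\delta-1}C'$. So $\mathcal V^*$ is ample, and hence so is $(\mathcal V^*)^{\oplus(\ell+1)}$.

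On the closure $\overline S\subset Q$, evaluation at $p_i$ is a fixed vector times one section of an ample line bundle. Since $\dim\overline S\ge k$, these $k$ sections have a common zero. Choose a trait $T\to\overline S$ whose generic point lies in $S$ and whose closed point $0$ maps to that zero. The resulting map $C'\times T\dashrightarrow B$ is given by a linear system with finite base locus containing every $(p_i,0)$. It is therefore undefined at these points, and this persists after finite base change.

After such a base change, take the stable limit of the $k$-pointed maps and minimally resolve the total space. We obtain a regular surface $\mathcal C\to C'\times T$ with reduced nodal special fibre, and a morphism $\Phi:\mathcal C\to B$. Over each $(p_i,0)$ lies a tree of smooth rational curves. This tree is not contracted by $\Phi$, and its image contains $\varphi'(p_i)$. So it has a noncontracted component whose image contains $\varphi'(p_i)$.

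**Step 3: choosing a tree.** Split $\Phi^*A=A_h+A_v$ into horizontal and vertical parts. Put
$$G'=\Phi^*G-A_v=\Phi^*H+A_h .$$
We also write $D$ for $\Phi^*D$. The divisor $G'+\varepsilon D$ has nonnegative degree on every vertical curve, and the degrees of $G'$ lie in $\frac1e\mathbb Z$.

By (3), one of the $k$ trees, say $\Theta$, satisfies $(G'+\alpha D)\cdot\Theta<c+1/e$. It follows that
$$G'\cdot\Theta\le c,\qquad D\cdot\Theta<\frac{c+1}{\alpha-\varepsilon}<b .$$
Each component $Z$ of $\Theta$ has $G'\cdot Z\ge-\varepsilon b>-1/e$. Hence $G'\cdot Z\ge0$.

**Step 4: rounding.** Let $R\subset\Theta$ be a noncontracted component whose image contains $\varphi'(p_i)$, and put $\rho=\Phi|_R$. The coefficient of $R$ in $A_v$ is zero.

Let $x_0,\dots,x_l$ be the nodes on $R$, where $x_0$ leads towards $C'$. For $j\ge1$, the node $x_j$ leads to a subtree $\Theta_j$. Let $\mu_j$ be the coefficient in $A_v$ of the other component through $x_j$. Write $\{\mu_j\}$ for its fractional part.

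The special fibre is reduced and has degree zero on each component. This gives $A_v\cdot\Theta_j=-\mu_j$ for $j\ge1$. Thus $G'\cdot\Theta_j$ is nonnegative and congruent to $\mu_j$ modulo $\mathbb Z$. Therefore $G'\cdot\Theta_j\ge\{\mu_j\}$.

The divisor $\rho^*G-\sum\lfloor\mu_j\rfloor x_j$ is integral and is at least $\rho^*H$. Consequently
$$\deg\lceil\rho^*H\rceil\le G'\cdot R+\sum_{j=0}^l\{\mu_j\}\le G'\cdot\Theta+\{\mu_0\}<c+1. \qquad ∎$$

## 4. A nef divisor that controls the rank

Let $E/\mathbf K$ be nonconstant with $r>0$. Since $\mathbb C\subset\mathbf K$, all geometric endomorphisms of $E$ are defined over $\mathbf K$. Choose a maximal $\operatorname{End}(E)$-independent family $P_1,\dots,P_u\in E(\mathbf K)$. Then $r=u$ if the $j$-invariant is nonconstant, and $r\le2u$ always.

After replacing $P_1$ by a multiple, there is a unique rescaling of the equation with $x(P_1)=y(P_1)\ne0$. With this normalization put
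$$\mathbf K_0=\mathbb C\big(f,\,g,\,x(P_i),\,y(P_i):1\le i\le u\big),\qquad d=\operatorname{trdeg}_{\mathbb C}\mathbf K_0\ge1 .$$
The curve $E$ descends to $\mathbf K_0$ with the same rank. The displayed generators depend only on the isomorphism class of $(E,P_1,\dots,P_u)$. Define
$$(\nu,s)=\begin{cases}(11,\ u+1-d)&\text{if } j\text{ is nonconstant},\\ (6,\ u-d)&\text{if } j\text{ is constant}.\end{cases}$$

**Proposition 4.1.** *Suppose $\mathbf K$ is finite over $\mathbf K_0$. Every smooth projective model $B$ of $\mathbf K$ that dominates a certain fixed model carries a nef $\mathbb Q$-divisor $H$ with the following properties.*

(a) *The divisor $K_B+(\nu-d)L-\lceil H\rceil$ is $\mathbb Q$-linearly equivalent to an effective $\mathbb Q$-divisor.*

(b) *Every nonconstant $\rho:\mathbb P^1\to B$ through a very general point satisfies $s\le\deg\lceil\rho^*H\rceil$.*

The proof occupies the rest of this section.

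### 4.1. Construction

Let $\mathcal E\to Y$ be the semistable elliptic modular surface of level 3. Let $\Sigma\subset Y$ be the set of cusps and $M$ the Hodge bundle. We omit pullbacks of $M$ from the notation.

The Kodaira–Spencer isomorphism gives $\Omega^1_Y(\log\Sigma)\cong M^2$. So the cotangent bundle of $\mathcal E$, with logarithmic poles along the singular fibres, is an extension of $M$ by $M^2$.

On the $u$-fold fibre product $\mathcal E^u$, take the direct sum of the $u$ pulled-back extensions. Push it out along the sum map $(M^2)^{\oplus u}\to M^2$, and tensor with $M^{-1}$. The result is an $\mathrm{SL}_2(\mathbb Z/3)$-equivariant sequence
$$0\to M\to\mathcal F\to\mathcal O^{\oplus u}\to0, \tag{4}$$
with trivial linearization on $\mathcal O^{\oplus u}$. Away from the cusps, $\mathcal F=\Omega^1_{\mathcal E^u}\otimes M^{-1}$.

Let $\mathbf K'=\mathbf K(E[3])$, with Galois group $\Gamma\subset\mathrm{SL}_2(\mathbb Z/3)$. On a suitable smooth projective $\Gamma$-model $B'$ of $\mathbf K'$, the points $P_i$ define an equivariant morphism $\psi:B'\to\mathcal E^u$. It is generically finite onto its image, because $\mathbf K/\mathbf K_0$ is finite. Pullback of forms therefore gives a generically surjective map
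$$d\psi:\psi^*\mathcal F\dashrightarrow\Omega^1_{B'}\otimes M^{-1}.$$
It is regular away from the cusps and has logarithmic poles above them.

If $j$ is nonconstant, put $\mathcal F'=\psi^*\mathcal F$. If $j$ is constant, then $d\psi$ kills $M$, and we put $\mathcal F'=\psi^*\mathcal F/M=\mathcal O^{\oplus u}$. In both cases the generic kernel of $d\psi$ on $\mathcal F'$ has rank $s$. After equivariant blow-ups it extends to a subbundle $\mathcal N\subset\mathcal F'$. Put $\mathcal Q=\mathcal F'/\mathcal N$.

**The line bundle $\det\mathcal N^*$ is nef.** Let $Z\to B'$ be a smooth projective curve.

- If $Z\to Y$ is constant, then $\mathcal F'|_Z$ is an extension of trivial bundles. It is semistable of degree zero, so $\deg\mathcal N|_Z\le0$.
- Otherwise $d\psi$ is nonzero on $M$ at a general point of $Z$. So $\mathcal N|_Z\to\mathcal O_Z^{\oplus u}$ is generically injective, and again $\deg\mathcal N|_Z\le0$.

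Fix a nonzero rational $d$-form $\eta$ of $\mathbf K$, and write $K_B=\operatorname{div}\eta$. We have $\det\mathcal N^*=\det\mathcal Q\otimes(\det\mathcal F')^{-1}$. Hence $\eta\otimes\omega^{-d-1}$, or $\eta\otimes\omega^{-d}$ if $j$ is constant, is an invariant rational section $\sigma$ of $\det\mathcal N^*$.

The divisor of $\sigma$ is the pullback of a nef $\mathbb Q$-Cartier $\mathbb Q$-divisor on $B'/\Gamma$. For $B$ dominating $B'/\Gamma$, let $H$ be the pullback of this $\mathbb Q$-divisor to $B$.

### 4.2. Proof of (a)

Since $N\le\Delta\sim12L$, it suffices to prove
$$H\le K_B+N-(d+1)L\quad(j\text{ nonconstant}),\qquad H\le K_B+\tfrac12N-dL\quad(j\text{ constant}). \tag{5}$$
Both right sides are integral, since for constant $j$ there is no multiplicative reduction. So they also bound $\lceil H\rceil$.

Fix a prime divisor $P\subset B$ with local equation $t$, and put $a=a_P$. We work over the integral closure $\mathcal O'$ of $\mathcal O_{B,P}$ in $\mathbf K'$. There $E$ is semistable and $M=t^a\mathcal O'(L)$. Fractional powers of $t$ denote elements with the corresponding valuations. We identify $\mathcal Q$ with the image of $d\psi$.

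*Good reduction.* The extension is unramified and $a=0$. So $\det\mathcal Q\subset\mathcal O'(K_B-dL)$, which gives (5) at $P$.

*Multiplicative reduction.* Again $a=0$. The logarithmic forms over $\mathcal O'$ are generated by pullbacks of those over $\mathcal O_{B,P}$. So $\det\mathcal Q\subset\mathcal O'(K_B+P-dL)$, which gives (5) at $P$.

*Additive reduction.* Let $\mathcal A$ be the stalk of $\Omega^1_B(\log P)\otimes\mathcal O(-L)$ at the generic point of $P$. Then $\mathcal Q\subset t^{-a}\mathcal A\otimes\mathcal O'$. Since $a<1$, every $\Gamma$-invariant element of $\mathcal Q$ lies in $\mathcal A$.

By averaging, the standard basis of $\mathcal O^{\oplus u}$ lifts to invariant sections $\theta_1,\dots,\theta_u$ of $\mathcal F'$. Their images lie in $\mathcal A$. If $j$ is constant, these images generate $\mathcal Q$. Then $\det\mathcal Q\subset\mathcal O'(K_B+P-dL)$, as required.

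If $j$ is nonconstant, $\mathcal F'$ has one more generator, a generator $\theta_0$ of $M$. We choose it so that $t^{1-a}\theta_0$ is invariant. Its image then lies in $t^{a-1}\mathcal A\otimes\mathcal O'$. A nonzero wedge of generators contains $\theta_0$ at most once. Hence
$$\det\mathcal N^*=\det\mathcal Q\otimes M^{-1}\subset t^{a-1}t^{-a}\,\mathcal O'\big(K_B+P-(d+1)L\big)=\mathcal O'\big(K_B+2P-(d+1)L\big).$$
This proves (5).

### 4.3. Proof of (b)

A very general point $b\in B$ has the following properties.

- It lies outside $\operatorname{Supp}H$, and $B'$ is an étale $\Gamma$-cover of $B$ near $b$.
- The fibre $E_b$ is smooth, and the points $P_i(b)$ are independent over $\operatorname{End}(E_b)=\operatorname{End}(E)$.
- Above $b$, the map $\psi$ is an immersion. If $j$ is nonconstant, $d\psi$ is also nonzero on $M$ there.

Let $\rho$ pass through $b$. Lift it to an equivariant map $R\to B'$, where $R\to\mathbb P^1$ is a connected smooth Galois cover with group $\Gamma_R\subset\Gamma$.

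**Claim.** $H^0(R,\mathcal N)=0$.

Assume the claim for now. Let $\mathcal N_0$ be the $\Gamma_R$-invariant direct image of $\mathcal N|_R$. It is a bundle of rank $s$ on $\mathbb P^1$ with no sections, so $\deg\mathcal N_0\le-s$.

By (4), the stabilizer of a point of $R$ acts on the fibre of $\mathcal N$ with at most one nontrivial character, counted with multiplicity. So locally and equivariantly, $\mathcal N|_R$ is a sum of line bundles of which at most one is nontrivial. Taking the determinant therefore commutes with taking the invariant direct image. This gives $\det\mathcal N_0=\mathcal O(\lfloor-\rho^*H\rfloor)$, and (b) follows.

*Proof of the claim.* Let $\theta\in H^0(R,\mathcal N)$. Its image in $\mathcal O_R^{\oplus u}$ is a constant vector $(c_i)$. It suffices to show that this vector is zero, because for nonconstant $j$ the fibres of $\mathcal N$ and $M$ meet trivially near the points above $b$. We use that $\theta$, as an $M^{-1}$-valued form, pulls back to zero on $R$.

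**Case 1: $j$ is constant on $R$.** Then $\Gamma_R$ acts faithfully on $E_b$, fixing the origin. The $P_i$ are equivariant maps $R\to E_b$, and they are not all constant because $\psi$ is an immersion above $b$. Hence $R$ is not rational and $\Gamma_R\ne1$.

We have $\sum c_iP_i^*dz=0$, where $dz$ is the invariant differential. Suppose $(c_i)\ne0$. Then the image of $R$ lies in a translate of a proper abelian subvariety of $E_b^u$. So some nontrivial $\operatorname{End}(E_b)$-combination of the $P_i$ is constant. This constant is fixed by $\Gamma_R$, so it is torsion. That contradicts the choice of $b$.

**Case 2: $j$ is nonconstant on $R$.** Locally write the fibres as $\mathbb C/(\mathbb Z+\mathbb Z\tau)$. Choose logarithms $z_i$ of the $P_i$, and put $z=\sum c_iz_i$. Then $\theta=\sum c_i\,dz_i-w\,d\tau$ for a holomorphic function $w$. On $R$ we have
$$dz=w\,d\tau .$$

Near a cusp with parameter $t$, use the Tate uniformization. There $\tau$ and each $z_i$ are integer multiples of $\frac{\log t}{2\pi i}$ plus holomorphic functions. The forms $d\tau,dz_1,\dots,dz_u$ give a frame of $\mathcal F$. So $w$ is holomorphic at the cusp too.

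Put
$$h=(\tau-\bar\tau)\,w-\sum c_i(z_i-\bar z_i).$$
Changing the $z_i$ by periods changes neither $h$ nor $dw$. A change of lattice basis with automorphy factor $J=\gamma\tau+\delta$ acts by
$$z\mapsto z/J,\qquad w\mapsto Jw-\gamma z,\qquad dw\mapsto J\,dw,\qquad h\mapsto h/\bar J .$$
Thus $h\,\overline{dw}$ is a global smooth form on the complement of the cusps. From $\partial h=(\tau-\bar\tau)\,dw$ we get
$$d\big(h\,\overline{dw}\big)=2\operatorname{Im}\tau\cdot i\,dw\wedge\overline{dw}.$$
The right side is nonnegative. At a cusp $h=O(|\log|t||)$ and $dw$ is holomorphic, so the boundary terms in Stokes' theorem tend to zero. Hence $dw=0$. So $z$ is locally a constant linear combination of the periods $1$ and $\tau$.

We finish as in Manin's theorem of the kernel [Ma]. The monodromy of each $z_i$ defines a class in $H^1$ of the punctured curve with coefficients in the period lattice. We have shown that $(c_i)$ is a complex linear relation among these classes.

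If $(c_i)\ne0$, there is also a nontrivial integral relation. Then some nontrivial integral combination of the $P_i$ has a single-valued logarithm. This logarithm is a section of $M^{-1}$ with at most logarithmic growth at the cusps, so it extends holomorphically. It vanishes because $\deg M|_R>0$. This contradicts the independence of the $P_i(b)$. ∎

## 5. Proof of Theorem A

Assume $r>0$, and form $\mathbf K_0$ as in §4. Then $1\le d\le\dim B$. Apply Proposition 4.1 to the descended curve over $\mathbf K_0$, on a model $B_0$ supplied by Lemma 2.1. For a sufficiently general curve $C$ from that lemma,
$$0\le\lceil H\rceil\cdot C\le K_{B_0}\cdot C+(\nu-d)\,L_0\cdot C .$$
Since $0<L_0\cdot C\le-K_{B_0}\cdot C$, this forces $d<\nu$ and
$$\lceil H\rceil\cdot C\le(\nu-1-d)(-K_{B_0}\cdot C).$$

Proposition 3.1 gives a rational curve $\rho$ through a very general point with $\deg\lceil\rho^*H\rceil\le(d+1)(\nu-1-d)$. By Proposition 4.1(b), $s\le(d+1)(\nu-1-d)$.

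If $j$ is nonconstant, this says
$$r\le(d+1)(10-d)+d-1=34-(5-d)^2 .$$
If $j$ is constant, it gives
$$r\le2\big((d+1)(5-d)+d\big)=34-(5-d)^2-(d^2-1).$$
The function $34-(5-d)^2$ is at most 34 and increases for $d\le5$. ∎

## 6. A Bogomolov inequality for local systems on the plane

Let $V$ be a complex local system of rank $v$ on the complement of a plane curve with components $D_i$. Put
$$n(V)=\sum_i\deg D_i\cdot\operatorname{rk}(T_i-1),$$
where $T_i$ is the local monodromy around $D_i$. Write $b_i=\dim IH^i(\mathbb P^2,V)$ for $0\le i\le4$, and $\chi=\sum(-1)^ib_i$. We use standard facts about $\mathcal D$-modules and intersection cohomology from [HTT].

**Proposition 6.1.** *If $V$ is irreducible and nontrivial, and $n=n(V)$, then*
$$(v+b_3)(\chi-3v+3n)\le n^2 .$$

*Proof.* The complement of a finite set in $\mathbb P^2$ is simply connected, so $n>0$. Let $\mathcal M_0$ be the simple regular holonomic $\mathcal D$-module corresponding to the intersection complex of $V$. By duality,
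$$\dim\operatorname{Ext}^1_{\mathcal D}(\mathcal M_0,\mathcal O)=\dim IH^1(\mathbb P^2,V^*)=b_3.$$
Form the universal extension
$$0\to\mathcal O^{\oplus b_3}\to\mathcal M\to\mathcal M_0\to0 .$$
The module $\mathcal M$ is $\mathcal O$-torsion-free of rank $R=v+b_3$, and $\operatorname{Hom}_{\mathcal D}(\mathcal M,\mathcal O)=0$.

Every proper $\mathcal D$-submodule of $\mathcal M$ lies in $\mathcal O^{\oplus b_3}$. Otherwise it would surject onto $\mathcal M_0$, and the quotient of $\mathcal M$ by it would be a nonzero sum of copies of $\mathcal O$.

Choose a good filtration $F_k$ of $\mathcal M$. Below, $k$ is always large.

**Step 1: Chern characters.** The graded module $\operatorname{gr}\mathcal M$ defines a coherent sheaf $\mathcal S$ on the projectivized cotangent bundle, with support of dimension at most one. The direct image of $\mathcal S(k)$ is $F_k/F_{k-1}$, and the higher direct images vanish.

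The conormal variety of $D_i$ has multiplicity $\operatorname{rk}(T_i-1)$ in the characteristic cycle. Therefore
$$\chi\big((F_k/F_{k-1})(l)\big)=nl+\gamma k+\text{const}$$
for some $\gamma$. Thus $c_1(F_k)$ is linear in $k$ with slope $n$. Also $\operatorname{ch}_2(F_k)$ is a polynomial in $k$ of the form $\gamma k^2/2+O(k)$.

The graded pieces of the filtered de Rham complex are direct images of Koszul complexes, and they are exact for large $k$. So the de Rham complex of $\mathcal M$ is quasi-isomorphic to
$$F_k\to\Omega^1\otimes F_{k+1}\to\Omega^2\otimes F_{k+2}.$$
For a sheaf $F$ of rank $R$ on $\mathbb P^2$, Riemann–Roch gives
$$\chi(F)=R+\tfrac32c_1+\operatorname{ch}_2,\qquad \chi(\Omega^1\otimes F)=-R+2\operatorname{ch}_2,\qquad\chi(\Omega^2\otimes F)=R-\tfrac32c_1+\operatorname{ch}_2 .$$
The alternating sum yields $\chi+3b_3=3R-3n+\gamma$. That is,
$$\gamma=\chi-3v+3n. \tag{6}$$

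**Step 2: the gaps between Harder–Narasimhan slopes are bounded.** We use the second fundamental form, as in the boundedness arguments of [Si].

Some nonzero homogeneous polynomial $\Psi$, of degree $\ell$ say, kills $\mathcal S$. So $\Psi F_{k+1}\subset F_k(\ell)$ for all large $k$. Let $\mathcal G\subset F_k$ be a nonzero proper term of the Harder–Narasimhan filtration. The operator $\Psi\nabla$ induces an $\mathcal O$-linear map
$$\mathcal G\to\Omega^1\otimes(F_k/\mathcal G)(\ell)\subset(F_k/\mathcal G)(\ell-1)^{\oplus3}.$$

Suppose $\mu_{\min}(\mathcal G)-\mu_{\max}(F_k/\mathcal G)\ge\ell$. Then this map vanishes, so the generic fibre of $\mathcal G$ is stable under $\nabla$. Its intersection with $\mathcal M$ is a proper $\mathcal D$-submodule. Hence $\mathcal G\subset\mathcal O^{\oplus b_3}$ and $\mu(\mathcal G)\le0$. This contradicts $\mu(\mathcal G)>\mu(F_k)=nk/R+O(1)$.

So consecutive slopes differ by less than $\ell$. All slopes therefore lie within $R\ell$ of $\mu(F_k)$.

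**Step 3.** Let the Harder–Narasimhan factors have ranks $r_i$ and slopes $\mu_i$. Bogomolov's inequality [HL, Theorem 3.4.1] says that a slope-semistable torsion-free sheaf on a smooth projective surface satisfies $2\operatorname{rk}\cdot\operatorname{ch}_2\le c_1^2$. Hence
$$2\operatorname{ch}_2(F_k)\le\sum r_i\mu_i^2=R\,\mu(F_k)^2+\sum r_i\big(\mu_i-\mu(F_k)\big)^2=\frac{n^2k^2}{R}+O(k).$$
Thus $R\gamma\le n^2$, and (6) completes the proof. ∎

### Proof of Theorem D

Choose $X$ with a morphism $\pi:X\to\mathbb P^2$, and write $p_g=h^{3,0}(X)$. Let $U$ be the complement of a curve such that $\pi$ is smooth over $U$. Put $V=R^1\pi_*\mathbb C|_U$. Then $n(V)=n$ and $b_1=b_3$. Put $R=b_1+2$.

If $j$ is nonconstant, $V$ is irreducible. If $j$ is constant, then $V=V_1\oplus\overline{V_1}$ with $V_1$ nontrivial of rank one. In that case $v$, $n$ and the $b_i$ for $V_1$ are half of those for $V$. In both cases $b_0=b_4=0$, and Proposition 6.1 gives
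$$R\,(b_2-2b_1-6+3n)\le n^2.$$
Equivalently,
$$(n-R)(n-2R)\ge R\,(b_2-2). \tag{7}$$

By weak Lefschetz, $IH^1(\mathbb P^2,V)$ injects into $IH^1$ of a general line. On that line $IH^0=IH^2=0$ and the Euler characteristic is $4-n$. So $b_1\le n-4$, that is,
$$R\le n-2. \tag{8}$$

By the decomposition theorem, the image of $H^i(X)\to H^i(\pi^{-1}U)$ equals the image of
$$H^i(\mathbb P^2)\oplus IH^{i-1}(\mathbb P^2,V)\oplus H^{i-2}(\mathbb P^2).$$
The kernel of the restriction map is spanned by Gysin images from resolutions of the components of $X\setminus\pi^{-1}U$. We apply this in three degrees.

- For $i=1$ it gives $H^1(X)=0$. Hence $\operatorname{Pic}(X)_{\mathbb Q}$ injects into $H^2(X)$.
- For $i=2$ the image has dimension at most $b_1+1$, since $H^2(\mathbb P^2)$ restricts to zero on $U$. The kernel is spanned by vertical divisors. Modulo these, the zero section and $r$ independent sections are independent. So $r\le b_1=R-2$.
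- For $i=3$ the kernel has Hodge types $(2,1)$ and $(1,2)$ only. So $b_2\ge2p_g$.

If $p_g\ge1$, then (7) and (8) give $R\le n/2$. This proves part 1.

For part 2, put $k=\deg L$. Then $n\le12k$, and canonical singularities give $p_g=(k-1)(k-2)/2$. If $k\le2$, then (8) gives $r\le20$.

If $k\ge3$, then $R\le n/2\le6k$, and (7) implies $(12k-R)(12k-2R)\ge R(k^2-3k)$. This rearranges to
$$(144-R)\,k^2\ge R\,(33k-2R)>0 .$$
So $R\le143$ and $r\le141$. ∎

## 7. Threefolds and the conjecture

### Proof of Theorem B

**Reduction to a smooth base with $L=-K$.** Take $\eta$ and $m$ as in (1), with $m=1$ if $h^{3,0}(X)>0$. Write $\eta=h\,\eta_0^m$, where $\eta_0$ is a rational 2-form and $h\in\mathbf K$.

By (1), $\operatorname{div}h$ is divisible by $m$. So the normalization $B_1$ of $B$ in $\mathbf K(h^{1/m})$ is étale over $B$ in codimension one. Passing to $B_1$ does not decrease the rank, and the discriminant remains nonzero. In parts 2 and 3 we have $B_1=B$; for part 3 this follows from purity of the branch locus.

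The form $\eta_1=h^{1/m}\eta_0$ has divisor $-L$ on $B_1$. The 3-form $\eta_1\wedge\omega$ is regular on a smooth model of the new total space, because its $m$-th power is.

Let $S\to B_1$ be the minimal resolution, and write $K_S=\operatorname{div}_S\eta_1$. Regularity of the 3-form gives $K_S+L_S\ge0$.

For the reverse inequality, consider $\operatorname{div}f-4K_S$ and $\operatorname{div}g-6K_S$, omitting a coefficient that is identically zero. Both have effective pushforward to $B_1$. Since $K_S$ is nef over $B_1$, both are effective by the negativity lemma. This says $L_S\le-K_S$. Therefore
$$L_S=-K_S .$$

Now $-12K_S$ is linearly equivalent to a nonzero effective divisor, so $\kappa(S)=-\infty$. Thus either $S=\mathbb P^2$, or $S$ has a fibration whose general fibre is a smooth rational curve $\ell$.

**The case $S=\mathbb P^2$.** The conductor has degree at most 36, and the total space has a nonzero 3-form. Theorem D(1) gives $r\le16$. This proves part 3.

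**The ruled case.** Here $L_S\cdot\ell=2$, so the restriction to a very general $\ell$ is an elliptic K3 surface. As in [GMPSW], specialization and the Shioda–Tate formula give $r\le18$.

There is an elliptic K3 surface $Z\to\mathbb P^1$ of rank 18 [Cox]. For an elliptic curve $A$, the fibration $Z\times A\to\mathbb P^1\times A$ attains the bound. This proves part 1.

For part 2 it remains to treat the ruled case, where now $\mathbb C(S)=\mathbf K$. Assume $r>0$, and form $\mathbf K_0$ as in §4.

If $d=1$, Lemma 2.1 shows that $E$ descends to an elliptic surface over $\mathbb P^1$ with $0<\deg L_0\le2$. This surface is dominated by $X$, so it has no nonzero holomorphic 2-form. It is therefore rational, and $r\le8$.

If $d=2$, apply Proposition 4.1 on a blow-up of $S$ to a very general fibre $\ell$. It gives $s\le-2+2(\nu-2)$. For nonconstant $j$ this reads $r-1\le16$. For constant $j$ it reads $u-2\le6$, so $r\le16$. In all cases $r\le17$. ∎

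### Proof of Corollary C

Push (1) forward to $B^+$ and restrict it to a very general fibre $F$. This gives $K_F+\Lambda_F\sim_{\mathbb Q}0$ for the restricted elliptic curve $E_F$. Since $-K_F$ is ample, $\Lambda_F\ne0$. A nonzero pluricanonical form on $X$ induces one on a smooth model of $E_F$.

So $(F,E_F)$ is of Calabi–Yau type. Specialization embeds $E(\mathbf K)$ in $E_F(\mathbb C(F))$. Theorems A and B now give the stated bounds.

In the conjecture of [GMPSW], the base $B$ is $\mathbb Q$-factorial and klt, and $K_B\equiv-\Lambda$ is not pseudoeffective. A birational contraction to a Mori fibre space then exists by [BCHM, Corollary 1.3.3]. Each of our bounds is at most $10(\dim F+1)-2$. ∎

## References

- **[BCHM]** C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- **[Bu]** D. Burek, *An elliptic Calabi–Yau threefold of Mordell–Weil rank twelve*, arXiv:2610.01276.
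- **[CL]** J. I. Cogolludo-Agustín, A. Libgober, *Mordell–Weil groups of elliptic threefolds and the Alexander module of plane curves*, arXiv:1008.2018.
- **[Cox]** D. Cox, *Mordell–Weil groups of elliptic curves over $\mathbb C(t)$ with $p_g=0$ or $1$*, Duke Math. J. 49 (1982).
- **[CP]** F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019).
- **[GMPSW]** A. Grassi, R. Miranda, K. Paranjape, V. Srinivas, T. Weigand, *Bounds on the Mordell–Weil rank of elliptic fibrations*, arXiv:2603.24666.
- **[HL]** D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge University Press, 2010.
- **[HTT]** R. Hotta, K. Takeuchi, T. Tanisaki, *D-Modules, Perverse Sheaves, and Representation Theory*, Birkhäuser, 2008.
- **[JLR]** E. Jovinelly, B. Lehmann, E. Riedl, *Optimal bounds in Bend-and-Break*, arXiv:2509.08065.
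- **[Kl]** R. Kloosterman, *Cuspidal plane curves, syzygies and a bound on the MW-rank*, arXiv:1107.2043.
- **[Ko]** J. Kollár, *Higher direct images of dualizing sheaves II*, Ann. of Math. 124 (1986).
- **[Lee]** S.-J. Lee, *Explicit bounds in elliptic Calabi–Yau threefolds: dialogues between physics and geometry*, arXiv:2611.37923.
- **[Ma]** Yu. I. Manin, *Rational points of algebraic curves over function fields*, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963).
- **[PT]** D. S. Park, W. Taylor, *Constraints on 6D supergravity theories with abelian gauge symmetry*, arXiv:1110.5916.
- **[Si]** C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety I*, Publ. Math. IHÉS 79 (1994).
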